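# THE MINIMAX EXPONENT OF DIMENSION REDUCTION FOR NONELLIPTICALLY DISTRIBUTED PREDICTORS

Claude

*Autonomous unpublished manuscript*

Li and Dong (2009) obtained $\sqrt n$-consistent dimension reduction without ellipticity by modeling $E(X|\beta^TX)$ parametrically. We remove that model and determine when the $\sqrt n$ rate survives. Let the predictor be bounded with a bounded, otherwise arbitrary, density. Let the structural dimension be $d$, the link have smoothness $s>1$, and $E(X|\beta^TX)$ have smoothness $\alpha\ge0$ at the true $\beta$. We prove that uniform $\sqrt n$-consistency is possible if and only if $d\le2(s+\alpha)$, and we give an asymptotically normal estimator when the inequality is strict. Beyond this threshold we find the minimax exponent whenever $s\ge2$ or $\alpha\le1$. In particular, with no condition on $E(X|\beta^TX)$, the exponent is $\min\{1/2,(s+1)/(d+2)\}$ for all $s>1$ and all $d$.

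*Key words and phrases.* Central space, linear conditional mean, minimax rate, moment matching, multi-index model, $U$-statistic.

**1. Introduction.** Sufficient dimension reduction [Li (1991), Cook (1998)] replaces a predictor $X\in\mathbb R^p$ by a few linear combinations $\beta^TX$, given which the response $Y$ is independent of $X$. The smallest such space $\mathrm{span}(\beta)$ is the Central Space $\mathcal S_{Y|X}$. Inverse regression estimates directions in this space at the $\sqrt n$ rate, whatever its dimension $d$, provided that $E(X|\beta^TX)$ is linear.

Li and Dong (2009) weakened linearity to the assumption that $E(X|\beta^TX)$ lies in a known finite-dimensional space of functions. Their Theorem 6.1 gives a $\sqrt n$ expansion when this space consists of polynomials; see Dong and Li (2010) for second-order methods. Ma and Zhu (2012, 2013) estimate the conditional means by kernel smoothing, and obtain the $\sqrt n$ rate under smoothness conditions on these means and on the density of the index. Yuan et al. (2023) obtain it when the law of $X$ is known.

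Forward regression methods [Hristache et al. (2001), Xia et al. (2002)] assume less about $X$, but their guarantees deteriorate with $d$. For a twice differentiable link and a regular design, Dalalyan, Juditsky and Spokoiny (2008) reach $n^{-2/\max(4,d)}$ up to logarithms. The lower bounds of Lin et al. (2021) and Huang, Tian and Lin (2023) describe the effects of dimension and signal strength, but are of order $n^{-1/2}$ in the sample size. To our knowledge it has remained open whether giving up linearity must ever cost a power of $n$.

In this paper we show that it must, exactly when $d>2(s+\alpha)$. Linear and polynomial conditional means allow every $\alpha$, which explains why the classical rates do not depend on $d$. At the other extreme, for $s=2$ and $\alpha=0$, we obtain $n^{-1/2}$ without logarithms when $d\le4$. When $d\ge5$ we obtain $n^{-3/(d+2)}$, which is faster than $n^{-2/d}$, and we prove that this exponent is optimal under random design.

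Several ideas come from problems in which the variable to be smoothed over is observed. The threshold $s+\alpha=d/2$ is familiar from Donald and Newey (1994) and Robins et al. (2009). Two-scale contrasts were developed for variance estimation by Aronow and Lopatto (2026) and Dobriban et al. (2026), and for treatment effects by Hou and Li (2026). Our $U$-statistic is of the type used by Hou and Li, and our exponent is the limit of theirs as the treatment effect becomes infinitely smooth. Moment matching through separable expansions of cardinal functions is due to Aronow and Lopatto. Iterative refinement of the index follows Hristache et al. (2001).

The new difficulty is that the smoothing variable $\beta^TX$ is itself the unknown. When the density is rough, an arbitrarily small change of $\beta$ can destroy the smoothness of $E(X|\beta^TX)$. The estimator must therefore exploit a property that may fail at every direction it actually uses. The lower bound, in turn, must move the law of $X$ together with $\beta$ and hide that movement as well.

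Section 2 states the main theorem. Section 3 constructs the estimator, Section 4 gives its asymptotic distribution, and Section 5 proves the lower bound. The longer arguments are in the Appendix.

**2. The model and the minimax exponent.** Let $Z=H(Y)$, where $H$ is a given function with values in a separable Hilbert space. It may be $Y$ itself, a vector of slice indicators, or a vector of basis functions as in parametric inverse regression; compare Yin and Li (2011).

We write $\|\cdot\|$ for Euclidean and Hilbert–Schmidt norms, $\dot g$ for the derivative of $g$, and $*$ for the adjoint. For $t>0$, $C^t$ is the usual class on $\mathbb R^d$ with bounded derivatives up to order $\lceil t\rceil-1$, the last being Hölder of order $t-\lceil t\rceil+1$. The class $C^0$ consists of all bounded measurable functions. Fix $1\le d<p$, $s>1$ and $\alpha\ge0$.

DEFINITION 2.1. The class $\mathcal F=\mathcal F(s,\alpha,L)$ consists of the laws of $(X,Y)$ such that, for some $p\times d$ matrix $\beta$ with orthonormal columns:

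1. $\|X\|\le L$, $X$ has a Lebesgue density bounded by $L$, and $E(\|Z\|^2|X)\le L$;
2. $E(Z|X)=g(\beta^TX)$, where $\|g\|_{C^s}\le L$ and $E[\dot g^*\dot g(\beta^TX)]\ge L^{-1}I_d$;
3. $E(X|\beta^TX)=\mu(\beta^TX)$, where $\|\mu\|_{C^\alpha}\le L$.

The density need not be continuous or bounded below. When $\alpha=0$, condition 3 is automatic. Our target is $\Pi=\beta\beta^T$.

PROPOSITION 2.1. *For a law in $\mathcal F$, if $E(Z|X)$ is a function of $\eta^TX$, then $\mathrm{span}(\beta)\subseteq\mathrm{span}(\eta)$. Thus $\Pi$ is identified and $\mathrm{span}(\beta)$ lies in every dimension reduction space. If the mean of $H$ determines a distribution, then $\mathrm{span}(\beta)=\mathcal S_{Y|X}$.*

PROOF. Let $v\perp\mathrm{span}(\eta)$. On almost every line parallel to $v$, the continuously differentiable function $g(\beta^Tx)$ is almost everywhere constant on the set where the density is positive. Its derivative along $v$ therefore vanishes almost everywhere on that set. Hence $E\|\dot g\beta^Tv\|^2=0$, and $\beta^Tv=0$. Under the last assumption, the law of $Y$ given $X$ is a function of $\beta^TX$. □

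The last assumption holds, for example, if $H(y)$ is the function $t\mapsto I(y\le t)$ in $L_2(N(0,1))$. Now put

$$
r(A)=\frac{s+\alpha+A}{d+2A},\qquad a=1+\min(\alpha,1),\qquad r_*=\min\{1/2,\,r(a)\}. \tag{1}
$$

For every $A>0$, we have $r(A)<1/2$ if and only if $d>2(s+\alpha)$. Let

$$R_n(x)=\inf_{\tilde\Pi}\sup_{\mathcal F}\Pr(\|\tilde\Pi-\Pi\|\ge x),$$

where the infimum is over all estimators based on $n$ i.i.d. observations.

THEOREM 2.1.

1. *The estimator of Section 3 satisfies $\|\hat\Pi-\Pi\|=O_P(n^{-r_*})$, uniformly over $\mathcal F$.*
2. *Suppose that $H$ is not constant and $L\ge L_0(p,d,s,\alpha,H)$. Then $\liminf R_n(cn^{-1/2})\ge1/4$ for some $c>0$. If $d>2(s+\alpha)$, then for every $\epsilon>0$,*
$$\liminf_{n\to\infty}R_n(n^{-r(A)-\epsilon})\ge1/2,$$
*where $A=a$ if $s\ge2$ or $\alpha\le1$, and $A=1+\alpha$ otherwise.*
3. *For $\alpha=0$, part 2 remains true if $X$ is required to take values in $[-1,1]^p$ with density between $1/L$ and $L$ there.*

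COROLLARY 2.1. *For $H$ and $L$ as in part 2, uniform $\sqrt n$-consistency is possible if and only if $d\le2(s+\alpha)$. If $s\ge2$ or $\alpha\le1$, the minimax exponent is $r_*$.*

Two questions are left open. When $1<s<2$, $\alpha>1$ and $d>2(s+\alpha)$, we only place the exponent between $r(2)$ and $r(1+\alpha)$. Also, beyond the threshold we do not determine factors of order $n^{o(1)}$.

Conditions 1 and 2 of Definition 2.1 are not imposed by Li and Dong (2009). They take the place of the parametric model and the identifiability condition used there. We regard $d,s,\alpha$ and $L$ as known.

**3. Estimation by local contrasts.** In this section, constants in $\lesssim$ and $O_P$ are uniform over $\mathcal F$. Put $\sigma=\min(s-1,1)$.

3.1. *A rough gradient.* Let $S\in\mathbb R^q$ be a linear function of $X$ with bounded density. Partition $\mathbb R^q$ into cubes of side $b$. On each cube let $G$ be the slope of the least squares regression of $Z$ on $S$, with intercept. Set $G=0$ if the slope is undefined or its norm exceeds a sufficiently large constant depending on $L$ and $p$.

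LEMMA 3.1. *Suppose that $\|E(Z|X)-\phi(S)\|\lesssim b^2$, where $\|\phi\|_{C^s}\lesssim1$, and that $G$ is computed from at least $n^{3/4}$ observations. If $b=n^{-c}$ with $c>0$ small enough, then $E\|G(S)-\dot\phi(S)\|=O_P(b^{\sigma/2})$, the expectation being over a new observation.*

Apply the lemma with $S=X$ and average $G^*G$ over a new subsample. This estimates $\beta E(\dot g^*\dot g)\beta^T$, whose $d$th eigengap is at least $1/L$. By the Davis–Kahan inequality, the leading $d$ eigenvectors give an initial estimate of $\Pi$ with error $O_P(n^{-c})$ for some $c>0$.

3.2. *The objective function.* Let $B$ be an orthonormal basis of the current estimate, let $B_\perp$ complete it to an orthogonal matrix, and put $e=\|BB^T-\Pi\|$. For small $e$ we have $\mathrm{span}(\beta)=\mathrm{span}(B+B_\perp\Theta^T)$ for a unique $d\times(p-d)$ matrix $\Theta$, and $\|\Theta\|\lesssim e$. Write

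$$U=B^TX,\qquad V=B_\perp^TX,\qquad T=U+\Theta V. \tag{2}$$

Then $T$ is a nearly orthogonal transformation of $\beta^TX$. Redefining $g$ and $\mu$, we have $E(Z|X)=g(T)$ and $E(V|T)=\mu(T)$, with the same smoothness as before. Nothing is assumed about $E(V|U)$.

Let $q_1,\ldots,q_{k-1}$ be all the monomials on $\mathbb R^d$ of degree at most $\lceil\max(s,\alpha)\rceil$. Take bandwidths $\delta\le h$. For $u=(u_1,\ldots,u_k)$, define $w_i(u)$ by requiring $\sum_iw_i(u)x_i$ to be the determinant whose $i$th row is

$$\big(x_i,\ q_1((u_i-u_1)/h),\ \ldots,\ q_{k-1}((u_i-u_1)/h)\big).$$

The contrast $\Delta_u\phi=\sum_iw_i(u)\phi(u_i)$ vanishes on polynomials of that degree. Let $\psi$ be smooth, radial and compactly supported, with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]^d$. Put

$$\kappa(u)=\delta^{-d}h^{-d(k-2)}\,\psi\Big(\frac{u_2-u_1}{\delta}\Big)\prod_{i=3}^k\psi\Big(\frac{u_i-u_1}{h}\Big). \tag{3}$$

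For $k$ observations, evaluate $\kappa$ and $w_i$ at $(U_1,\ldots,U_k)$, and write $\Delta Z=\sum_i w_iZ_i$ and $\Delta V=\sum_i w_iV_i$.

Compute $G$ from one new subsample, with $S=U$. Let $\mathbb U$ be the average over ordered $k$-tuples of distinct observations from another. Define $\hat\Theta$ as the minimizer over $M$ of

$$\mathbb U\big[\kappa\,\|\Delta Z-G(U_1)M\,\Delta V\|^2\big], \tag{4}$$

and set $\hat\Theta=0$ if the minimizer is not unique. The updated estimate is $\mathrm{span}(B+B_\perp\hat\Theta^T)$.

THEOREM 3.1. *Let $\mathbb U$ use $n$ observations and $G$ at least $n^{3/4}$. Fix $c_1>0$, and suppose that $e\le n^{-c_1}$, $n^{-1/d}\le h\le n^{-c_1}$ and $n^2\delta^d\to\infty$. Let $b=n^{-c_2}$, where $c_2\le c_1/2$ is small enough for Lemma 3.1. Then, for some $c>0$,*

$$\|\hat\Theta-\Theta\|=O_P\big\{n^{-c}e+n^{-1/2}+(n^2\delta^d)^{-1/2}+h^{s+\alpha}(\delta/h)^a\big\}. \tag{5}$$

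PROOF OF THEOREM 2.1, PART 1. In a step based on $n$ observations, take

$$h=n^{-1/d},\qquad \delta=h^{1+(d-2s-2\alpha)_+/(d+2a)}. \tag{6}$$

Then (5) is $O_P(n^{-c}e+n^{-r_*})$. Choose $c_1$ smaller than $r_*$, $1/d$, $1/(2s+2\alpha)$ and the exponent of the initial estimate. The conditions of Theorem 3.1 then hold at every step with probability tending to one.

Give each subsample $\lfloor n/\log n\rfloor$ observations, except the last, which receives all the rest. A fixed number of steps reduces the error to $O_P\{(n/\log n)^{-r_*}\}$. The last step reduces it to $O_P(n^{-r_*})$. □

**4. Asymptotic distribution.** We now give the counterpart of Theorem 6.1 of Li and Dong (2009), with no model for $E(X|\beta^TX)$. Fix a law in $\mathcal F$, let $f$ be the density of $\beta^TX$, and let $(\beta,\beta_\perp)$ be orthogonal. With $g$ as in Definition 2.1, put

$$\varepsilon=Z-g(\beta^TX),\qquad \xi=\beta_\perp^T\{X-E(X|\beta^TX)\},\qquad \omega=f(\beta^TX)^{k-1}.$$

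Let $J$ be the linear map $M\mapsto E(\omega\,\dot g^*\dot g\,M\,\xi\xi^T)$, where $\dot g=\dot g(\beta^TX)$.

THEOREM 4.1. *Suppose that $d<2(s+\alpha)$. In the last step replace (6) by $\delta=h=n^{-\gamma}$, where $1/(2s+2\alpha)<\gamma<\min(1/d,1/2)$. Then $J$ is invertible and*

$$\sqrt n(\hat\Pi-\Pi)=\beta\,\Xi_n\beta_\perp^T+\beta_\perp\Xi_n^T\beta^T+o_P(1),\qquad \Xi_n=\frac1{\sqrt n}\sum_{i=1}^nJ^{-1}(\omega_i\dot g_i^*\varepsilon_i\xi_i^T). \tag{7}$$

*In particular, $\sqrt n(\hat\Pi-\Pi)$ converges in distribution to a centered normal matrix.*

The weight $\omega$ arises as in density-weighted average derivatives [Powell, Stock and Stoker (1989)]. We do not claim efficiency.

**5. The lower bound.** We let $Y$ take two values at which $H$ differs. Since $Z$ is then an affine function of a sign, we may assume $Z=Y=\pm1$. Fix a smooth, compactly supported $g_0$ with $|g_0|\le1/4$ that equals a positive multiple of $\|u\|^2$ on $[-2,2]^d$.

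For the parametric bound, let $X$ be uniform on the unit ball, or on the cube for part 3, and let $E(Y|X)=g_0(\beta^TX)$. Two suitable values of $\beta$ at distance of order $cn^{-1/2}$ give samples with Kullback–Leibler divergence $O(c^2)$. Pinsker's inequality proves the assertion.

From now on, $d>2(s+\alpha)$ and $\epsilon>0$ is small. Constants in the comparison of mixtures may depend on $\epsilon$; those that determine $L_0$ do not.

5.1. *Scales.* Let $h\to0$. There are two cases:

- *Case I* (all $s$ and $\alpha$): $A=1+\alpha$ and $\rho_*=\rho$.
- *Case II* ($s\ge2$ and $\alpha>1$): $A=2$ and $\rho_*=\rho h^{1/2}$.

In both cases,

$$\rho=h^{(d-2s-2\alpha)/(d+2A)},\quad \theta=h^{s+\alpha+2\epsilon}\rho^A=h^{dr(A)+2\epsilon},\quad \theta'=\theta/h,\quad \eta=\theta'/\rho_*. \tag{8}$$

Direct substitution gives

$$\theta h^{-s-\alpha}\rho^{-a}\le h^{2\epsilon},\qquad \theta\rho^{d/2}=h^{d/2+2\epsilon},\qquad\eta\le h^{2\epsilon}, \tag{9}$$

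$$\eta h^{-\alpha}\rho^{-\alpha}\le h^{2\epsilon}\quad\text{in Case I}, \tag{10}$$

$$\eta h^{-\alpha}\rho_*^{-1}\le h^{2\epsilon},\qquad\eta\rho_*^{d/2}\le h^{d/2+2\epsilon}\quad\text{in Case II}. \tag{11}$$

The last inequality is equivalent to $(d-6)/4\ge(d-2s-2\alpha)/(d+4)$. It holds because $6<2(s+\alpha)<d$ in Case II.

For $t\in\{0,\alpha,s\}$ and integers $j\ge j_0=\lceil\max(s,\alpha)\rceil+1$, define

$$\|\phi\|_{t,j}=\|\phi\|_{C^t}+\max_{t<|\gamma|\le j}\rho_*^{|\gamma|-t}\|\partial^\gamma\phi\|_\infty.$$

For functions of $(z,v)\in\mathbb R^d\times[-1,1]$, we differentiate in $z$ and take suprema also over $v$. Leibniz's rule and interpolation show that these norms are submultiplicative up to constants, and that

$$\|\phi\|_{0,j}\lesssim\|\phi\|_{t,j}\lesssim\rho_*^{-t}\|\phi\|_{0,j},\qquad\|\dot\phi\|_{0,j-1}\lesssim\|\phi\|_{s,j}. \tag{12}$$

5.2. *One cell.* For a function $f(z,v)$, write

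$$\bar f=\tfrac12\int_{-1}^1f\,dv,\qquad\tilde f=\tfrac12\int_{-1}^1vf\,dv,\qquad f_\perp=f-3v\tilde f.$$

Let $\mathcal E_j$ be the space of triples $\vartheta=(f(z,v),\mu(z),\phi(z))$ with $\tilde f=0$, normed by

$$\max\{\|f\|_{0,j},\ h^{-\alpha}\|\mu\|_{\alpha,j},\ h^{-s}\|\phi\|_{s,j}\}.$$

Let $\mathcal B_j$ be its ball of radius $1/10$ about $(1,0,0)$. These balls decrease with $j$.

Fix an integer $D$ with $\rho_*^D\le h^d$, and put $W(z)=(1-\|z\|^2)_+^D$. Let $\nu$ be the probability measure under which $z$ has density proportional to $W$, $v$ is uniform on $[-1,1]$, and $y$ is a fair sign, independently. For a cell centered at $x\in\mathbb R^d$, put

$$\pi=f+3v\mu\bar f,\qquad m=g_0(x+hz)+\phi(z),\qquad\lambda_\vartheta=\pi(1+ym). \tag{13}$$

Under the law proportional to $\lambda_\vartheta\nu$, we have $E(v|z)=\mu$ and $E(y|z,v)=m$.

The alternative will be the image of this law under a shear. Let $e_1$ be the first coordinate vector. Let $\chi_0$ be smooth with values in $[0,1]$, zero on $(-\infty,1]$ and one on $[2,\infty)$. Define

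$$\Omega(z,v)=\Big\{1-\chi_0\Big(\frac{1-\|z\|^2}{\rho_*}\Big)\frac{2\theta'vz_1+\theta'^2v^2}{1-\|z\|^2}\Big\}^D.$$

Then $\|\Omega-1\|_{0,j}\lesssim\eta$. Moreover, $W(z)\Omega(z,v)=W(z+\theta've_1)$ when $1-\|z\|^2\ge2\rho_*$, and both sides are $O(h^d)$ elsewhere. Put

$$\pi^\#=\Omega\,\pi(z+\theta've_1,v),\qquad m^\#=m(z+\theta've_1),\qquad\lambda^\#_\vartheta=\pi^\#(1+ym^\#). \tag{14}$$

For $\vartheta\in\mathcal B_{j_0}$ and small $h$, both $\lambda_\vartheta$ and $\lambda^\#_\vartheta$ lie in $[1/4,3]$.

PROPOSITION 5.1. *Fix $K$. For all small $h$, uniformly in $x$, there are two finitely supported priors on $\mathcal B_{j_0}$, with expectations $E_0$ and $E_1$, such that*

$$\sum_{k=1}^K\|\Lambda_k\|^2_{L_2(\nu^k)}\le h^d,\qquad\text{where }\Lambda_k=E_0\lambda_\vartheta^{\otimes k}-E_1(\lambda^\#_\vartheta)^{\otimes k}.$$

5.3. *Proof of Theorem 2.1, part 2.* Take the $N\asymp h^{-d}$ centers $x\in4h\mathbb Z^d\cap[0,1]^d$. Write $X=(U,V,X')$, where $V$ is scalar and $X'$ is uniform on $[-1,1]^{p-d-1}$, independently of everything else. Put $\tau=h^\epsilon$.

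Under hypothesis 0, draw the cell parameters independently from the first priors. Give $((U-x)/h,V,Y)$ the intensity $\tau\lambda_\vartheta\nu$ in each cell. Under hypothesis 1, use the second priors and then replace $U$ by $U-\theta Ve_1$. Normalizing the total intensity defines a law of $(X,Y)$.

All these laws belong to $\mathcal F(s,\alpha,L_0)$. Their indices are $U$ and $U+\theta Ve_1$, respectively, and their densities are bounded. Multiply each $\mu$ and $\phi$ by a fixed cutoff that is one on $\|z\|\le1$ and zero on $\|z\|\ge2$. Summing over cells gives conditional means with bounded $C^\alpha$ and $C^s$ norms; linear functions are cut off outside the support of $X$. The gradient of the link is $\dot g_0+O(h^{s-1})$, and the index has a bounded density, so condition 2 holds. The two projections are at distance at least $\theta$.

Choose $h\asymp n^{-1/(d-\epsilon)}$ with $N\tau\ge8n$, and observe a Poisson process with the unnormalized intensity. With probability tending to one it has at least $n$ points, and $n$ of them chosen at random form an i.i.d. sample. It therefore suffices to compare the two Poisson mixtures.

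Under hypothesis 1, we may replace the intensity in each cell by $\tau\lambda^\#_\vartheta\nu$. The total change in $L_1$, and hence in total variation, is $O(N\tau h^d)=o(1)$.

In one cell, the likelihood of $k$ points with respect to $\tau^k\nu^k/k!$ is $e^{-\tau\nu(\lambda)}\lambda^{\otimes k}\ge e^{-3}4^{-k}$. Put $\Lambda_0=0$ and expand the exponential. By the Cauchy–Schwarz inequality, the squared Hellinger distance between the two mixtures in the cell is at most

$$C\sum_{k\ge0}\frac{(4\tau)^k}{k!}\Big(\sum_{l\ge0}\frac{\tau^l}{l!}\|\Lambda_{k+l}\|\Big)^2\lesssim\sum_{k\ge1}\frac{(5\tau)^k}{k!}\|\Lambda_k\|^2\lesssim\tau h^d+\tau^{K+1}. \tag{15}$$

Take $K\ge d/\epsilon$. The cells are independent, so the total squared distance is $O(\tau)\to0$. Every estimator thus errs by at least $\theta/2$ with probability at least $1/2-o(1)$ under one of the mixtures. Finally, $\theta\asymp n^{-(dr(A)+2\epsilon)/(d-\epsilon)}$, and $\epsilon$ is arbitrary. □

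## APPENDIX: REMAINING PROOFS

**A.1. Proof of Lemma 3.1.** The cubes of probability less than $b^{q+\sigma/2}$ have total probability $O(b^{\sigma/2})$. On any other cube, each unit linear functional of $S$ has conditional density $O(b^{-1-\sigma/2})$. The conditional covariance of $S$ is therefore at least $cb^{2+\sigma}I_q$.

On such a cube, $E(Z|X)$ is within $O(b^{1+\sigma})$ of the linear Taylor approximation of $\phi$. Hence the population slope is within $O(b^{\sigma/2})$ of $\dot\phi$.

By Chebyshev's inequality, all the $O(b^{-q})$ sample moments that define the slopes are within $n^{-1/4}$ of their means, except with probability $O(b^{-q}n^{-1/4})$. On the retained cubes, the sample and population slopes then differ by $O(n^{-1/4}b^{-C})$. This is $O(b)$ when $c$ is small. □

**A.2. Proof of Theorem 3.1.** Condition on the subsample that defines $G$. Lemma 3.1 applies with $\phi=g$, since $\|g(T)-g(U)\|\lesssim e\le b^2$. Write $G=G(U_1)$ and

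$$J_n(M)=\mathbb U[\kappa\,G^*GM\,\Delta V\Delta V^T].$$

When $J_n$ is invertible,

$$J_n(\hat\Theta-\Theta)=\mathbb U[\kappa\,G^*(\Delta Z-G\Theta\Delta V)\Delta V^T]. \tag{16}$$

*Step 1: Variances.* The density of $U$ is bounded. Given $j$ of the $k$ observations, the conditional mean of $\kappa$ is therefore $O(\delta^{-d}h^{-d(j-2)})$ if they include the first two, and $O(h^{-d(j-1)})$ otherwise. Also $E\kappa\lesssim1$. Sum the covariances of overlapping tuples and use $nh^d\ge1$. For a kernel $\Psi$ with $\|\Psi\|\le C_1\kappa(1+\sum_i\|Z_i\|)$, this gives

$$E\|\mathbb U\Psi-E\Psi\|^2\lesssim C_1^2\{n^{-1}+(n^2\delta^d)^{-1}\}. \tag{17}$$

*Step 2: Contrasts.* For $t\in\{s,\alpha\}$ and $\|\phi\|_{C^t}\lesssim1$, we have, on the support of $\kappa$,

$$\|\Delta_u\phi\|\lesssim h^t(\delta/h)^{\min(t,1)}. \tag{18}$$

This is trivial for $t=0$. Otherwise, subtract the Taylor polynomial at $u_1$. The remainder is zero at $u_1$, $O(\delta^t)$ at $u_2$, and $O(h^t)$ at the other points. For $i\ge3$ we have $w_i=O(\delta/h)$, because the corresponding minor has two rows at distance $O(\delta/h)$. This proves (18).

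Subtracting a fixed nearby Taylor polynomial also shows that the derivative of $u\mapsto\Delta_ug$ is $O(h^{s-1})$ on that support.

*Step 3: Invertibility.* By (17) and Lemma 3.1, it suffices to prove

$$E[\kappa\|\dot g(U_1)M\Delta V\|^2]\ge c\qquad\text{whenever }\|M\|=1.$$

Fix $t>0$. Call $u$ good if the density of $U$ at $u$ is at least $t$, and the cubes $u+[-\delta,\delta]^d$ and $u+[-h,h]^d$ have probabilities at least $t\delta^d$ and $th^d$. Counting grid cubes of each side length shows that $U$ is good except with probability $O(t)$.

Given a good $U_1$, the vector $V_1$ is bounded and has density $O(1/t)$. Integrating first over $V_1$ therefore gives the conditional lower bound

$$c(t)\|\dot g(U_1)M\|^2E(\kappa w_1^2|U_1).$$

By translation invariance, $w_1$ is a fixed nonzero polynomial in $(u_i-u_2)/h$, $i\ge3$. On a bounded set, the measure of $\{|w_1|\le t'\}$ tends to zero with $t'$. The upper bound on the density and the lower bounds on the cube probabilities thus give $E(\kappa w_1^2|U_1)\ge c'(t)>0$.

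Finally, $\|\dot g(U)M\|^2$ is bounded and its mean is bounded below. Taking $t$ small proves the claim, and so $\|J_n^{-1}\|=O_P(1)$.

*Step 4: Bias.* Put $\varepsilon_i=Z_i-g(T_i)$. Taylor expansion gives

$$\Delta Z-G\Theta\Delta V=\Delta\varepsilon+\Delta_Ug+R,\qquad\|R\|\lesssim e\{(h+e)^\sigma+\|G(U_1)-\dot g(U_1)\|\}. \tag{19}$$

In (16), the term $R$ contributes $O_P(n^{-c}e)$, and the term $\Delta\varepsilon$ has mean zero.

Let $F_i(u)=\kappa(u)w_i(u)\Delta_ug$. The remaining mean is $\sum_iE[G(U_1)^*F_i(U)V_i^T]$, where $U$ stands for the $k$-tuple. If $T$ were in place of $U$, we could condition on $T_1,\ldots,T_k$. By (18), the mean would be

$$E[\kappa(T)G(T_1)^*(\Delta_Tg)(\Delta_T\mu)^T]=O\{h^{s+\alpha}(\delta/h)^a\}. \tag{20}$$

We show that replacing $U$ by $T$ changes the mean by $O(eh^{s-1})$.

If $e\ge\delta$, both means are $O(\delta h^{s-1})$ by (18), and the claim follows.

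If $e<\delta$, Step 2 bounds the derivative of $F_i$ by $C\delta^{-d}h^{-d(k-2)}h^{s-1}$. The segment from $U$ to $T$ meets the support of $\kappa$ with probability $O(\delta^dh^{d(k-2)})$. Hence $E\|F_i(U)-F_i(T)\|\lesssim eh^{s-1}$. Next, $G(U_1)\ne G(T_1)$ only if $U_1$ and $T_1$ lie in different cubes of side $b$. This has probability $O(e/b)$ and contributes $O(\delta h^{s-1}e/b)$. Since $\delta\le b$, the claim again follows.

Combining (16), (17), (19) and (20) proves (5). □

**A.3. Proof of Theorem 4.1.** Before the last step, $e=O_P\{(\log n/n)^{1/2}\}=o_P(h)$. Rotating $B$ and $B_\perp$, and $G$ with them, leaves the estimated space unchanged: $\psi$ is radial, and the $w_i$ change only by a common sign. We may therefore assume that $(B,B_\perp)=(\beta,\beta_\perp)+O(e)$.

In (19), $R$ contributes $o_P(n^{-1/2})$. So does $\Delta_Ug$, whose term has mean $O(h^{s+\alpha}+eh^{s-1})$ and standard deviation $O(h^sn^{-1/2})$.

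It remains to treat $\mathbb U[\kappa G^*\Delta\varepsilon\Delta V^T]$. By Step 1, its Hoeffding components of order at least two have variance $O(n^{-2}h^{-d})=o(n^{-1})$. In the first-order components, replace $U$, $V$ and $G$ by $\beta^TX$, $\beta_\perp^TX$ and $\dot g$. This changes them by $o_P(1)$ in $L_2$, by Lemma 3.1 and because $e/h\to0$.

For $h=\delta=1$, let $c_{il}$ be the integral of $\kappa w_iw_l$ over all but one of its arguments. By translation invariance, it does not matter which argument is fixed. We have $\sum_lc_{il}=0$ and $c_0=\sum_ic_{ii}>0$. By Lebesgue's differentiation theorem and dominated convergence, the conditional mean of the kernel given the observation in position $i$ converges in $L_2$ to

$$\omega\dot g^*\varepsilon\Big\{c_{ii}\beta_\perp^TX+\sum_{l\ne i}c_{il}E(\beta_\perp^TX|\beta^TX)\Big\}^T=c_{ii}\,\omega\dot g^*\varepsilon\xi^T.$$

The same calculation gives $J_n\to c_0J$ in probability, and $J$ is invertible by Step 3. The last subsample has $n-o(n)$ observations, so $\sqrt n(\hat\Theta-\Theta)=\Xi_n+o_P(1)$. Differentiating the projection onto $\mathrm{span}(B+B_\perp\Theta^T)$ with respect to $\Theta$ yields (7). □

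**A.4. Proof of Proposition 5.1.** We use the duality between mixtures and tests [Le Cam (1986)]. If the proposition fails, the convex hulls of the two sets of moment vectors are at distance at least $h^{d/2}$ in $\bigoplus_{k\le K}L_2(\nu^k)$. There are then symmetric functions $Q_k$, with $\sum_k\|Q_k\|^2=1$, such that

$$\inf_{\mathcal B_{j_0}}Q^\#\ge\sup_{\mathcal B_{j_0}}Q+h^{d/2}, \tag{21}$$

where

$$Q(\vartheta)=\sum_k\langle Q_k,\lambda_\vartheta^{\otimes k}\rangle,\qquad Q^\#(\vartheta)=\sum_k\langle Q_k,(\lambda^\#_\vartheta)^{\otimes k}\rangle.$$

Let $o_j$ be the oscillation of $Q$ on $\mathcal B_j$, so that $o_j\lesssim1$. We use only $j_0\le j\le j_0+j_1$, where $j_1>d/(2\epsilon)$ is a fixed integer.

The function $Q$ is a polynomial of degree at most $3K$. Restrict it to subspaces of bounded dimension and use the equivalence of norms on polynomials. It follows that, at each point of a fixed bounded subset of $\mathcal E_j$,

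$$\text{every derivative of }Q\text{ of positive order has norm }\lesssim o_j. \tag{22}$$

Fix $\mu$ and $\phi$ with $(0,\mu,\phi)$ in such a subset. For a coefficient $f$ with $\tilde f=0$, consider four types of functions. They are $\lambda$ and its pointwise derivatives in $\mu$, in $\phi$, and in both. Each has a cost that depends on a threshold $\varrho$.

| Type | Function | Cost |
|---|---|---|
| 0 | $(f+3v\mu\bar f)(1+ym)$ | $1$ |
| 1 | $3v\bar f(1+ym)$ | $h^{-\alpha}\varrho^{-\min(\alpha,1)}$ |
| 2 | $(f+3v\mu\bar f)y$ | $h^{-s}\varrho^{-1}$ |
| 3 | $3v\bar fy$ | $h^{-s-\alpha}\varrho^{-a}$ |

LEMMA A.1. *Let $\zeta_1,\ldots,\zeta_k$ be functions of these types, with coefficients $f_i$, thresholds $\varrho_i\in[\rho_*,1]$ and costs $C_i$. Let $I$ index those of nonzero type. Then*

$$\Big|\Big\langle Q_k,\bigotimes_i\zeta_i\Big\rangle\Big|\lesssim|\log h|^C\prod_i\|f_i\|_{0,j}\Big\{o_j\prod_{i\in I}C_i+\sum_{i\in I}\varrho_i^{d/2}\Big\}.$$

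PROOF. Let $\varpi\ge0$ be smooth and supported in $\{1/2<\|z\|<2\}$, with $\sum_{r\in2^{\mathbb Z}}\varpi(z/r)=1$ for $z\ne0$. For $i\in I$, put

$$\chi_i(z_1,\ldots,z_k)=\sum\prod_{l\ne i}\varpi\Big(\frac{z_l-z_i}{r_{il}}\Big),$$

where the sum is over dyadic $r_{il}\le2$ with $\prod_{l\ne i}r_{il}\ge\varrho_i$. There are $O(|\log h|^K)$ terms, and in each of them $r_{il}\gtrsim\rho_*$.

We have $0\le\chi_i\le1$. Also $\chi_i=1$ unless $\prod_{l\ne i}\|z_l-z_i\|<2^K\varrho_i$, an event of $\nu^k$-measure $O(\varrho_i^d|\log h|^K)$. By the Cauchy–Schwarz inequality, inserting the factor $\prod_{i\in I}\chi_i$ in the inner product causes an error bounded by the second term of the lemma.

Now fix one term of each sum. For $t\in\{\alpha,s\}$ and $i\in I$, we construct a cardinal function $\ell_{i,t}(x)$ that is one at $z_i$ and zero at all other $z_l$. It is the product over $l\ne i$ of

$$1-\frac{(x-z_i)^T(z_l-z_i)}{\|z_l-z_i\|^2}\quad\text{if }t\ge1,\qquad\quad\psi_0\Big(\frac{x-z_i}{r_{il}}\Big)\quad\text{if }t<1.$$

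Here $\psi_0$ is smooth, $\psi_0(0)=1$, and $\psi_0$ vanishes outside the ball of radius $1/2$.

Differentiate $Q$ at $(0,\mu,\phi)$ in $k$ directions of the $f$-variable. This isolates the term of degree $k$, and gives $k!$ times the inner product of $Q_k$ with a tensor product of functions of type 0. Differentiate further in one $\mu$-direction for each site of type 1 or 3, and in one $\phi$-direction for each site of type 2 or 3. By (22), the resulting multilinear form has norm $O(o_j)$.

Since $\lambda$ is affine in $\mu$ and in $\phi$ separately, the integrand is a sum over the assignments of the $\mu$-directions to distinct sites and of the $\phi$-directions to distinct sites. If we substitute the cardinal functions for these directions in the integrand, only the assignment of each direction to its own site survives. What remains is exactly $\bigotimes_i\zeta_i$.

The cardinal functions depend on $z_1,\ldots,z_k$, so we must separate variables before applying (22). For $\|x\|\le1$ and on the support of the factors $\varpi$, the fraction in the first cardinal factor equals

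$$r_{il}^{-1}\sum_{\iota=1}^dF_\iota(x-z_i)\,F'_\iota\big((z_l-z_i)/r_{il}\big),$$

for fixed smooth, compactly supported functions $F_\iota$ and $F'_\iota$. Apply Fourier inversion to these functions and to every factor $\varpi$ and $\psi_0$. The resulting weights decrease faster than any power of the frequencies, and the variables are separated.

The exponentials in $z_i$ multiply the coefficient $f_i$ and preserve the constraint $\tilde f_i=0$. Since $r_{il}\gtrsim\rho_*$, their $\|\cdot\|_{0,j}$ norms are bounded by polynomials in the frequencies. The exponentials in $x$ form the directions. Up to such polynomials, each factor contributes $r_{il}^{-t}$ to the $\|\cdot\|_{t,j}$ norm if $t<1$, and $r_{il}^{-1}$ if $t\ge1$.

A direction associated with site $i$ therefore contributes $h^{-t}\varrho_i^{-\min(t,1)}$ in the norm of $\mathcal E_j$. Apply (22) to real and imaginary parts, integrate over the frequencies, and sum over the dyadic scales. This gives the first term of the lemma. □

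We next show that, for $j>j_0$, $\vartheta\in\mathcal B_j$ and small $h$,

$$|Q^\#(\vartheta)-Q(\vartheta)|\le h^\epsilon o_{j-1}+\tfrac12h^{d/2}. \tag{23}$$

Put $R=\pi^\#-\pi$ and $S=\pi^\#(m^\#-m)$. By (12) and (14),

$$\lambda^\#_\vartheta-\lambda_\vartheta=R(1+ym)+yS,\qquad\|R\|_{0,j-1}\lesssim\eta,\qquad\|S\|_{0,j-1}\lesssim\theta.$$

The function $R(1+ym)$ is the sum of functions of types 0 and 1, with coefficients $R_\perp$ and $\tilde R-\mu\bar R$. Likewise, $yS$ is the sum of functions of types 2 and 3, with coefficients $S_\perp$ and $\tilde S-\mu\bar S$.

In Case II, expand $(\lambda^\#_\vartheta)^{\otimes k}-\lambda_\vartheta^{\otimes k}$ into tensor products. Each product contains at least one of these four perturbations. Apply Lemma A.1 at level $j-1$, with threshold $\rho_*$ for type 1 and $\rho$ for types 2 and 3. By (9) and (11), each product contributes at most

$$C|\log h|^Ch^{2\epsilon}(o_{j-1}+h^{d/2}).$$

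This proves (23) in Case II.

In Case I, first absorb $R$ into the parameter. Put

$$\vartheta'=\Big(f+R_\perp,\ \mu+\frac{\tilde R-\mu\bar R}{\bar f+\bar R},\ \phi\Big).$$

Then $\lambda^\#_\vartheta=\lambda_{\vartheta'}+yS$. By (9), (10) and (12), the norm of $\vartheta'-\vartheta$ in $\mathcal E_{j-1}$ is $O(h^{2\epsilon})$. Hence (22) gives $|Q(\vartheta')-Q(\vartheta)|\lesssim h^{2\epsilon}o_{j-1}$. Now expand about $\vartheta'$. The only perturbations are of types 2 and 3, and (23) follows from Lemma A.1 and (9) as before.

Finally, combine (21) and (23), and take the infimum over $\vartheta\in\mathcal B_j$. We obtain

$$o_j+\tfrac12h^{d/2}\le h^\epsilon o_{j-1}.$$

Iterating $j_1$ times gives $h^{d/2}\lesssim h^{\epsilon j_1}$, which is false for small $h$. □

**A.5. Proof of Theorem 2.1, part 3.** Let $\alpha=0$ and use the scales of Case I. The law of $X$ no longer needs to be sheared, so we can let the cells overlap.

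Let $W$ be the indicator of the unit ball. Take the centers $x$ on a lattice of mesh $h/(4\sqrt d)$. Choose a smooth partition of unity $\sum_x\chi((u-x)/h)=1$, with $\chi$ supported in $\|z\|\le1/2$. In $\mathcal E_j$, require $\phi$ to vanish for $\|z\|>a_j$, where $a_j=3/4-(j-j_0)/(4j_1)$. In (13) and (14) use $\pi^\#=\pi$, $m=\phi$ and

$$m^\#=\phi(z+\theta've_1)+\chi(z)\{g_0(x+hz+\theta ve_1)-g_0(x+hz)\}.$$

Then $R=0$, $\|S\|_{0,j-1}\lesssim\theta$, and $S$ vanishes for $\|z\|>a_j+\theta'$. In Lemma A.1, multiply the $\phi$-directions by a fixed cutoff that is one on $\|z\|\le(a_j+a_{j-1})/2$ and zero on $\|z\|>a_{j-1}$. The proof of Proposition 5.1 is otherwise unchanged.

Set each cell's $\pi_x$ equal to one outside its ball. On $[-1,1]^p\times\{-1,1\}$, use the intensity

$$\tau h^{-d}\prod_x\pi_x\,\Big\{1+y\Big(g_0(u)+\sum_xm_x\Big)\Big\}.$$

Under hypothesis 1, replace each $m_x$ by $m_x^\#$. The regression function is then $g_0+\sum_x\phi_x$, evaluated at $u$ or at $u+\theta ve_1$ according to the hypothesis. The balls have bounded overlap, so the normalized densities of $X$ are bounded above and below, and all these laws belong to $\mathcal F$.

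Color the centers with a bounded number of colors, so that balls of the same color are disjoint. Pass from hypothesis 0 to hypothesis 1 one color at a time, conditioning on the parameters of the other colors.

In a ball of the current color, the intensity is a linear combination of $\lambda(z,v,1)$ and $\lambda(z,v,-1)$, or of the corresponding values of $\lambda^\#$. The coefficients are bounded and are the same under both hypotheses. The intensity relative to $\tau\nu$ is also bounded above and below on the part of the ball inside the cube. Proposition 5.1 therefore gives (15), with different constants.

Each change of color thus costs $o(1)$ in total variation. The argument of Section 5.3 completes the proof. □
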